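\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\Widim}{Widim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Mean dimension of Brody curves]{Brody curves, mean dimension, and the first Chern class of a homogeneous manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

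\begin{abstract}
We solve Gromov's problem of evaluating the mean dimension of the space of Brody curves for every compact homogeneous complex manifold, with an arbitrary hermitian metric. The mean dimension is twice the largest density of the first Chern class along a Brody curve. This was known for projective spaces, and is new already for Grassmannians and quadrics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

By a theorem of Brody \cite{Br}, a compact complex manifold $X$ fails to be hyperbolic exactly when it carries a nonconstant entire curve with bounded derivative. Fix a hermitian metric on $X$, and let $\B(X)$ be the space of holomorphic maps $f\colon\C\to X$ with $|f'|\le 1$. This space is compact, $\C$ acts on it by translation, and its dimension is often infinite. Gromov \cite{Gr} introduced the mean dimension $\mdim\B(X)$, which counts real parameters per unit area of the plane, and raised the problem of evaluating it.

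The answer for projective space is expressed through a density. Let $Q_R=[0,R]^2\subset\C$. For a closed real $2$-form $\alpha$ on $X$, put
\[
\rho(X,\alpha)=\lim_{R\to\infty}\frac1{R^2}\sup_{f\in\B(X)}\int_{Q_R}f^*\alpha .
\]
The limit exists by subadditivity, and by Stokes' theorem it depends only on the de Rham class of $\alpha$. Let $H$ be the hyperplane class of $\PP^N$. Building on work of Eremenko \cite{Er}, Gromov proved that $\mdim\B(\PP^N)\le 4N\rho(\PP^N,H)$. Matsuo and Tsukamoto \cite{MT} obtained the lower bound $2(N+1)\rho(\PP^N,H)$, and Tsukamoto \cite{Ts} showed that this is the exact value. Da Costa \cite{dC} proved that the mean dimension vanishes for Hopf surfaces. To our knowledge, no exact formula with a nonzero value was available beyond projective spaces.

In this paper we treat all \emph{homogeneous} targets, that is, compact connected complex manifolds whose tangent bundle is generated by global holomorphic vector fields. They need not be K\"ahler, and the metric need not have any symmetry.

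\begin{theorem}\label{th:main}
Let $X$ be a compact homogeneous complex manifold with a hermitian metric. Then
\[
\mdim\B(X)=2\rho(X,c_1(X)).
\]
The metric mean dimension of $\B(X)$, for the distance of Section~\ref{sec:mdim}, has the same value.
\end{theorem}

Inserting the first Chern classes of the standard examples gives the following.

\begin{corollary}
The mean dimension of $\B(X)$ is $2N\rho(X,H)$ for a Grassmannian of subspaces of $\C^N$, and $2n\rho(X,H)$ for a smooth $n$-dimensional quadric. Here $H$ is the hyperplane class of the Pl\"ucker embedding and of the standard embedding respectively. It is zero for every compact homogeneous manifold with $c_1(X)=0$ in real cohomology, in particular for Calabi--Eckmann manifolds.
\end{corollary}

Some hypothesis on $X$ is needed. A K3 surface containing a smooth rational curve has $c_1=0$, but its space of Brody curves has positive mean dimension because it contains $\B(\PP^1)$. We do not obtain a formula for arbitrary targets.

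The proofs in \cite{MT,Ts} use the positivity of $T\PP^N$, which makes the linearized Cauchy--Riemann operator uniformly surjective along a curve that is nowhere almost constant. The tangent bundle of a homogeneous manifold is only semipositive, and this surjectivity fails, for instance along a curve contained in a line of a quadric. For the upper bound we keep Tsukamoto's strategy of estimating the metric mean dimension, and we count small eigenvalues in the spirit of the holomorphic Morse inequalities \cite{De}. For the lower bound we do not invert the Cauchy--Riemann operator at all. We modify a curve in one region at a time, by Birkhoff factorization (see \cite{PS}) of loops in its isotropy groups. Many such modifications can be superposed provided each decays like $|z|^{-3}$. The main point, Proposition~\ref{prop:key}, is that the equations expressing this decay have nondegenerate solutions.

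Section~\ref{sec:prelim} collects definitions and standard facts. The upper bound is proved in Section~\ref{sec:upper}. Modifications are studied in Section~\ref{sec:mod}, and the lower bound is deduced in Section~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Mean dimension}\label{sec:mdim}
Let $\B_\lambda$ be the space of entire curves in $X$ with $|f'|\le\lambda$, with the topology of locally uniform convergence, and let $\B=\B_1$. Write $T^af=f(\cdot+a)$ and
\[
d_R(f,g)=\max_{z\in Q_R}\dist(f(z),g(z)).
\]
By unique continuation, each $d_R$ is a distance defining the topology.

For a compact metric space, $\Widim_\eps$ is the least dimension of a polyhedron to which the space maps continuously with fibers of diameter less than $\eps$. We write $\#_\eps$ for the least number of sets of diameter less than $\eps$ that cover the space. Put
\[
\mdim\B_\lambda=\lim_{\eps\to0}\lim_{R\to\infty}\frac{\Widim_\eps(\B_\lambda,d_R)}{R^2},
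\qquad
S(\eps)=\lim_{R\to\infty}\frac{\log\#_\eps(\B,d_R)}{R^2}.
\]
The metric mean dimension is $\lim_{\eps\to0}S(\eps)/|\log\eps|$, when this limit exists. Tiling by squares shows that $S(\eps)\le R^{-2}\log\#_\eps(\B,d_R)$ for every $R$. Rescaling the plane gives
\begin{equation}\label{eq:scale}
\mdim\B_\lambda=\lambda^2\mdim\B .
\end{equation}
We use two known results. The first is the inequality of Lindenstrauss and Weiss \cite{LW}:
\begin{equation}\label{eq:LW}
\mdim\B\le\liminf_{\eps\to0}S(\eps)/|\log\eps| .
\end{equation}
The second is Gromov's lemma \cite[\S1.1]{Gr}: a closed ball of radius $r$ in a normed space of real dimension $N$ has $\Widim_\eps=N$ for $\eps<r$.

\subsection{Homogeneous manifolds}
From now on $X$ is homogeneous of dimension $n$. Let $\g$ be the Lie algebra of its automorphism group, which is a complex Lie group. We write $\xi\cdot x\in T_xX$ for the infinitesimal action and $\g_x$ for the isotropy algebra at $x$. Thus $T_xX=\g/\g_x$, and $TX$ is the pull-back of the universal quotient bundle under the map $x\mapsto\g_x$ into a Grassmannian.

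Fix a hermitian inner product on $\g$. The quotient metric on $TX$ has semipositive curvature. Let $\kappa$ be its first Chern form, and put $\rho=\rho(X,\kappa)$. The metric that defines $\B_\lambda$ remains the given one.

\begin{lemma}\label{lm:close}
Let $f\in\B_\lambda$ with $\lambda\le2$, and let $g$ be an entire curve with $\dist(f,g)\le\delta$ on $\C$, where $\delta$ is small. Then $g\in\B_{\lambda+C\delta}$, and $|\int_{Q_R}(f^*\kappa-g^*\kappa)|\le CR$ for $R\ge1$.
\end{lemma}

\begin{proof}
On discs of a fixed small radius, both curves lie in one coordinate chart. By Cauchy's estimates their derivatives differ by $O(\delta)$. For the second assertion, apply Stokes' theorem to the geodesic homotopy between $f$ and $g$.
\end{proof}

\subsection{Invariant measures}
For a translation invariant probability measure $\mu$ on $\B_\lambda$, put
\[
\rho(\mu)=\int\Big(\int_{Q_1}f^*\kappa\Big)d\mu(f).
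\]
The \emph{orbit averages} of $f$ are the measures $R^{-2}\int_{Q_R}\delta_{T^af}\,da$. An entire curve $f$ is \emph{recurrent} if $T^{a_j}f\to f$ for some sequence $a_j\to\infty$.

\begin{lemma}\label{lm:ergodic}
There are an ergodic measure $\mu$ on $\B$ with $\rho(\mu)=\rho$ and a recurrent curve $f$ in its support whose orbit averages converge to $\mu$.
\end{lemma}

\begin{proof}
Every invariant measure on $\B$ satisfies $\rho(\mu)\le\rho$. A weak limit of orbit averages of curves that maximize $\int_{Q_R}f^*\kappa$ gives equality, and hence so does one of its ergodic components $\mu$. By the ergodic theorem, almost every $f$ lies in the support and has orbit averages converging to $\mu$. Such an $f$ returns to each of its neighborhoods with positive frequency.
\end{proof}

\section{Eigenvalue estimates and the upper bound}\label{sec:upper}

For $f\in\B$, let $E=f^*TX$, with the quotient metric and its Chern connection $\nabla$. Put $D=\nabla_x+i\nabla_y$ and $\Theta=i[\nabla_x,\nabla_y]$. Then $0\le\Theta\le C$ and $DD^*=\nabla^*\nabla+\Theta$. Norms in this section are $L^2$-norms.

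\begin{lemma}\label{lm:count}
Let $f\in\B$, let $Q$ be a square of integer side $R\ge1$, and let $0<\sigma\le1$. There is a linear contraction $\Pi$ from $L^2(Q,E)$ to a complex Hilbert space of dimension
\[
N\le\int_Qf^*\kappa+C\sigma R^2+CR
\]
such that $\|u\|\le\|\Pi u\|+\sigma^{-1/2}\|Du\|$ for all smooth $u$ with compact support in the interior of $Q$. The constant $C$ is independent of $f$, $R$, and $\sigma$.
\end{lemma}

\begin{proof}
Place $Q$ in a square torus of side $R+4$. The map $z\mapsto\g_{f(z)}$ on $Q$ extends to a smooth map from the torus to the Grassmannian, with uniformly bounded derivative. Indeed, divide the complement of $Q$ into unit squares, extend over the edges by geodesics, fill in the squares, and smooth. The fillings have bounded Lipschitz constants because the Grassmannian is compact and simply connected. Pulling back the quotient bundle extends $(E,\nabla)$ to the torus with bounded curvature. By Riemann--Roch, the index of $D$ is $\int_Qf^*\kappa+O(R)$.

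Let $\Pi$ be the projection onto the eigenspaces of $D^*D$ with eigenvalue at most $\sigma$. The inequality for $u$ is then clear. Since $D^*D$ and $DD^*$ have the same nonzero spectrum, it remains to show that $DD^*$ has at most $C\sigma R^2+CR$ eigenvalues not exceeding $\sigma$.

Let $A$ be the complement of $Q$ in the torus. Since $\Theta\ge0$ on $Q$,
\[
\|D^*v\|^2\ge\|\nabla v\|^2-C_0\|v\|_A^2 .
\]
Divide $A$ into $O(R)$ squares of a fixed small side $s$. In the radial gauge on each of them, the connection form is $O(s)$. If $v$ has mean zero on each square in this gauge, the Poincar\'e inequality gives $C_0\|v\|_A^2\le\frac12\|\nabla v\|^2$, provided $s$ is small enough. Thus $\|D^*v\|^2\ge\frac12\|\nabla v\|^2$ on a subspace of codimension $O(R)$.

By the min-max principle, it suffices to count the eigenvalues of $\nabla^*\nabla$ up to $2\sigma$. The domination inequality of \cite{HSU} states that $\Tr e^{-t\nabla^*\nabla}\le n\Tr e^{-t\Delta}$, where $\Delta\ge0$ is the scalar Laplacian. On our torus the right side is at most $C(1+R^2/t)$. Taking $t=1/(2\sigma)$ finishes the proof.
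\end{proof}

\begin{proposition}\label{prop:upper}
$\limsup_{\eps\to0}S(\eps)/|\log\eps|\le2\rho$.
\end{proposition}

\begin{proof}
For small $v\in T_xX$, let $\phi_x(v)=e^\xi x$, where $\xi$ is the lift of $v$ orthogonal to $\g_x$. This is smooth in $x$ and holomorphic in $v$, and $\phi_x(v)=x+v+O(|v|^2)$ in local coordinates. A holomorphic curve close to $f\in\B$ can be written $g=\phi_f(v_g)$, with $v_g$ a section of $E$. In coordinates, the equation $\partial_{\bar z}g=0$ reads
\[
\partial_v\phi\;\partial_{\bar z}v_g+\partial_{\bar x}\phi\;\overline{f'}=0 .
\]
Here $\partial_{\bar x}\phi$ is holomorphic in $v$ and is $O(|v|^2)$. Hence, if $g$ and $\tilde g$ are both within $\delta$ of $f$, then $u=v_g-v_{\tilde g}$ satisfies
\begin{equation}\label{eq:diff}
|Du|\le C\delta|u| .
\end{equation}

Fix $\sigma$, and put $R=\lceil\log^2\eps\rceil$, $Q=[-2,R+2]^2$, and $A=Q\setminus[-1,R+1]^2$. Let $\chi$ be a cut-off function with bounded gradient, supported in the interior of $Q$ and equal to $1$ on $Q\setminus A$. Suppose that $g,\tilde g\in\B$ are within $\delta$ of $f$ on $Q$. Lemma~\ref{lm:count} and \eqref{eq:diff} give
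\[
\|\chi u\|\le\|\Pi\chi u\|+C\sigma^{-1/2}\big(\delta\|\chi u\|+\|u\|_A\big).
\]
Choose $\delta$, depending only on $\sigma$, so that the term containing it is absorbed. The mean value inequality for $g-\tilde g$ in local charts now yields
\begin{equation}\label{eq:determine}
d_R(g,\tilde g)\le C\|\Pi\chi v_g-\Pi\chi v_{\tilde g}\|+C_\sigma\sqrt R\,\sup_A\dist(g,\tilde g).
\end{equation}

We subdivide $\B$ three times. Recording approximate values on a grid divides it into $\exp(C_\delta R^2)$ classes of diameter at most $\delta$ over $Q$. In each class we choose a curve $f$.

Next, $A$ is covered by $O(R)$ small discs. On each of them we record a chart and $O(|\log\eps|)$ Taylor coefficients, with accuracy $\eps^3$. This divides each class into $\exp(CR\log^2\eps)=\exp(O(R^2))$ classes of diameter at most $\eps^2$ over $A$.

Finally, $\Pi\chi v_g$ lies in a ball of radius $CR$ in $\C^N$. Recording it with accuracy a small multiple of $\eps$ takes at most $(CR/\eps)^{2N}$ classes. By \eqref{eq:determine}, the resulting classes have $d_R$-diameter less than $\eps$ when $\eps$ is small. Therefore
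\[
S(\eps)\le C_\sigma+2\big(\rho+C\sigma+o(1)\big)\log(CR/\eps).
\]
Divide by $|\log\eps|$, and let $\eps\to0$ and then $\sigma\to0$.
\end{proof}

\section{Modifications of entire curves}\label{sec:mod}

\subsection{The construction}
Let $\s\subset\g$ be a complex subalgebra, and put
\[
X_\s=\{x\in X\mid\g_x\subset\s\}.
\]
This closed set is preserved by $e^\xi$ for $\xi\in\s$. For an entire curve $f$ in $X_\s$, the spaces $\g_{f(z)}$ form a holomorphic subbundle $I_f$ of $\C\times\s$.

Fix a bounded convex domain $B\subset\C$ with smooth boundary and $0\in B$. Let $\Hs$ be the Sobolev space $H^1(\partial B,\s)$. It is a Hilbert space on which the pointwise bracket is continuous. The Cauchy integral gives a splitting $\eta=\eta_++\eta_-$, $\Hs=\Hs_+\oplus\Hs_-$, which is bounded in both $H^1$ and $L^2$. Elements of $\Hs_+$ extend holomorphically to $B$. Elements of $\Hs_-$ extend holomorphically to the exterior and vanish at $\infty$.

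By the Campbell--Hausdorff formula and the inverse function theorem, every small $\eta\in\Hs$ has a unique small factorization
\[
e^\eta=e^{-\alpha}e^\beta,\qquad\alpha\in\Hs_+,\quad\beta\in\Hs_- .
\]
The factors depend holomorphically on $\eta$, and $\beta=\eta_-+O(\|\eta\|^2)$.

Let $\Hs_f\subset\Hs$ consist of the sections of $I_f$, and let $P_f\colon\Hs\to\Hs_f$ be the pointwise orthogonal projection. If $\eta\in\Hs_f$, then $e^\alpha f=e^\beta f$ on $\partial B$. By Morera's theorem,
\[
f_\eta=e^\alpha f\ \text{ on }\overline B,\qquad f_\eta=e^\beta f\ \text{ on }\C\setminus B
\]
defines an entire curve in $X_\s$. We call it a \emph{modification} of $f$.

Define maps with values in $\s\oplus\s$ by
\[
M_0(\eta)=\Big(\oint_{\partial B}\eta\,dz,\ \oint_{\partial B}z\eta\,dz\Big),\qquad M(\eta)=M_0(\beta).
\]
Then $M(\eta)=M_0(\eta)+O(\|\eta\|^2)$. The equation $M(\eta)=0$ says that $\beta=O(|z|^{-3})$ at $\infty$. In that case the maximum principle, applied to $\alpha$ and $z^3\beta$, gives
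\begin{equation}\label{eq:decay}
\dist(f_\eta(z),f(z))\le C_B\|\eta\|(1+|z|)^{-3},\qquad z\in\C.
\end{equation}

We need the derivative of this construction. Let $\eta$ vary in $\Hs_f$, and write $g=f_\eta$, $k=e^\alpha$, $\gamma=e^\beta$. Differentiating $e^\eta=k^{-1}\gamma$ gives
\[
\vartheta:=\Ad(k)\,\frac{e^{\operatorname{ad}\eta}-1}{\operatorname{ad}\eta}\,\dot\eta=\dot\gamma\gamma^{-1}-\dot kk^{-1}.
\]
The map $\dot\eta\mapsto\vartheta$ is an isomorphism from $\Hs_f$ onto $\Hs_g$, and
\begin{equation}\label{eq:deriv}
\dot\gamma\gamma^{-1}=\vartheta_-,\qquad\dot kk^{-1}=-\vartheta_+ .
\end{equation}
If $M(\eta)=0$, then $\dot\gamma\gamma^{-1}=\dot\beta+O(|z|^{-4})$, and so $\dot M=M_0(\vartheta)$.

Call an entire curve $g$ in $X_\s$ \emph{regular} if no nonzero $\s^*$-valued polynomial $\ell(z)$ of degree at most one annihilates $\g_{g(z)}$ for all $z$. This condition is translation invariant. By the identity theorem, it can be tested on any disc or on $\partial B$, and it is open under uniform convergence there.

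Since $\Hs_g$ is stable under multiplication by smooth functions, $g$ is regular exactly when $M_0\colon\Hs_g\to\s\oplus\s$ is onto. Thus $M|_{\Hs_f}$ is a submersion at every small zero $\eta$ for which $f_\eta$ is regular.

\subsection{Existence of regular modifications}
The next lemma is a standard fact on analytic sets in infinite dimensions (see \cite{Ra}). We include its short proof.

\begin{lemma}\label{lm:analytic}
Let $M$ be a holomorphic map from an open subset of a complex Hilbert space to $\C^p$. If the zero set $A$ of $M$ is nonempty, then it contains a nonempty complex submanifold of finite codimension.
\end{lemma}

\begin{proof}
Consider the submanifolds $Y$ of finite codimension that contain $A$ near some point $x\in A$. Their codimension is at most $p$. Otherwise some affine subspace of dimension $p+1$ would meet $A$ in the isolated point $x$, which is impossible for $p$ equations.

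Take $Y$ of maximal codimension, and work in a small connected chart of $Y$ at $x$. Suppose that a component of $M$ is not identically zero there. Let $j\ge1$ be the least order of a derivative of this component that does not vanish identically on $A$. Some derivative of order $j-1$ then vanishes on $A$ and has nonzero differential at a point of $A$. Its zero set contradicts the maximality of the codimension. Hence $M=0$ on the chart.
\end{proof}

\begin{proposition}\label{prop:key}
Let $f$ be a recurrent entire curve, and let $\s$ be the subalgebra generated by the $\g_{f(z)}$, $z\in\C$. There are arbitrarily small $\eta\in\Hs_f$ such that $M(\eta)=0$ and $f_\eta$ is regular.
\end{proposition}

\begin{proof}
For a curve $g$ in $X_\s$, let $L(g)$ be the $\C(z)$-vector space of rational $\s^*$-valued functions $\ell$ such that $\ell(z)$ annihilates $\g_{g(z)}$ away from the poles. Let $L_p(g)$ consist of its polynomial elements of degree at most $p$. We shall find $\eta$ with $L(f_\eta)=0$.

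\smallskip
\emph{Step 1: choice of $\eta$.} Fix a small ball about $0$ in $\Hs_f$. Consider pairs $(Y,L)$ of the following kind. The set $Y$ is a nonempty connected submanifold of finite codimension in the ball, on which $M=0$. The space $L$ is a $\C(z)$-subspace contained in $L(f_\eta)$ for all $\eta\in Y$. By Lemma~\ref{lm:analytic}, there is such a pair with $L=0$. Choose a pair for which $\dim L$ is maximal.

For fixed $p$, the space $L_p(f_\eta)$ is the kernel of the linear map
\begin{equation}\label{eq:kernel}
\ell\longmapsto\ell\circ\Ad(e^\alpha)\big|_{I_f},
\end{equation}
which is defined on a finite-dimensional space and depends holomorphically on $\eta$. On a dense open subset of $Y$, therefore, $\eta\mapsto L_p(f_\eta)$ is a holomorphic map of constant rank into a Grassmannian. Its fibers are submanifolds of finite codimension. By the maximality of $\dim L$, we have $L_p(f_\eta)\subset L$ on this dense open set.

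Baire's theorem now provides $\eta\in Y$ such that $g=f_\eta$ satisfies $L(g)=L$. Let $\fr\subset\s\otimes\C(z)$ be the annihilator of $L$. It defines a holomorphic map $a\mapsto\fr_a$ from $\PP^1$ to a Grassmannian of $\s$. This is the smallest rational family of subspaces with $\g_{g(a)}\subset\fr_a$.

\smallskip
\emph{Step 2: $\fr$ is a subalgebra.} Fix a polynomial $\ell\in L$. For holomorphic $\psi\colon B\to\s$, define a holomorphic section of $I_g^*$ over $B$ by
\[
b(\psi)(z)=\ell(z)\big([\psi(z),\,\cdot\,]\big)\big|_{\g_{g(z)}} .
\]
The map $b$ commutes with multiplication by holomorphic functions. It vanishes on sections of $I_g$, because each $\g_{g(z)}$ is a subalgebra annihilated by $\ell(z)$.

The expression \eqref{eq:kernel} vanishes identically on $Y$. Differentiating along $Y$ and using \eqref{eq:deriv}, we get $b(\vartheta_+)=0$ for $\vartheta$ in a subspace of finite codimension in $\Hs_g$. Hence
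\[
V=\{b(\vartheta_+)\mid\vartheta\in\Hs_g\}
\]
is finite dimensional. For $a\in\C$, put
\[
\fr'_a=\{\xi\in\s\mid b(\xi)\in(z-a)V\}.
\]
This is the projection to $\s$ of the kernel of $(\xi,v)\mapsto b(\xi)-zv+av$, a linear map between finite-dimensional spaces that is affine in $a$. Thus, apart from finitely many values of $a$, the spaces $\fr'_a$ form a rational family.

Let $a\in B$ and $\xi\in\g_{g(a)}$. Choose a holomorphic section $\tilde\xi$ of $I_g$ near $\overline B$ with $\tilde\xi(a)=\xi$. Then $\vartheta=\tilde\xi/(z-a)$ belongs to $\Hs_g$, and $\vartheta_+=(\tilde\xi-\xi)/(z-a)$. It follows that $b(\xi)=-(z-a)b(\vartheta_+)$. So $\g_{g(a)}\subset\fr'_a$. By minimality, $\fr_a\subset\fr'_a$ for all but finitely many $a$.

If $\xi\in\fr'_a$ and $a\in B$, then $b(\xi)$ vanishes at $z=a$. Therefore $\ell(a)$ annihilates $[\fr_a,\g_{g(a)}]$. This says that $\ell([\xi,\cdot\,])\in L(g)=L$ for every $\xi\in\fr$, and so $\ell$ annihilates $[\fr,\fr]$. Since $L$ is spanned by polynomials, $[\fr,\fr]\subset\fr$.

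\smallskip
\emph{Step 3: conclusion.} By continuity, $\fr_\infty$ is a subalgebra of $\s$. For $a\notin B$,
\[
\g_{f(a)}=\Ad(e^{-\beta(a)})\g_{g(a)}\subset\Ad(e^{-\beta(a)})\fr_a ,
\]
and the right side tends to $\fr_\infty$ as $a\to\infty$. By recurrence, $f(z+a_j)\to f(z)$ for some $a_j\to\infty$. Hence $\g_{f(z)}\subset\fr_\infty$ for every $z$. The definition of $\s$ gives $\fr_\infty=\s$, that is, $L(g)=L=0$.
\end{proof}

\section{The lower bound}\label{sec:lower}

A modification \emph{at} $a\in\C$ is obtained by applying the construction of Section~\ref{sec:mod} to $T^af$ and translating back. We first use widely separated modifications to produce a measure carried by regular curves. We then modify those curves on a dense packing of large domains.

\subsection{A measure carried by regular curves}

\begin{proposition}\label{prop:measure}
For each $\lambda>1$ there are a subalgebra $\s$ and an invariant probability measure $\mu'$ on $\B_\lambda$ such that $\rho(\mu')=\rho$ and $\mu'$-almost every curve is a regular curve in $X_\s$.
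\end{proposition}

\begin{proof}
Take $\mu$ and $f$ from Lemma~\ref{lm:ergodic}, and $\s$ as in Proposition~\ref{prop:key}. Let $B$ be the unit disc, and let $\delta>0$ be small. Choose $\eta_0\in\Hs_f$ with $\|\eta_0\|<\delta$ and $M(\eta_0)=0$, such that $g_0=f_{\eta_0}$ is regular. Choose $\tau>0$ so that every curve in $X_\s$ within $2\tau$ of $g_0$ on $\overline B$ is regular.

The map $M|_{\Hs_f}$ is a submersion at $\eta_0$. Moreover $P_g\to P_f$ in operator norm when $g\to f$ uniformly on $2\overline B$. Apply the implicit function theorem to $\vartheta\mapsto M(P_g(\eta_0+\vartheta))$, with $g$ as a parameter. We obtain $\tau'>0$ with the following property. Every curve $g$ in $X_\s$ within $2\tau'$ of $f$ on $2\overline B$ has a modification $g_\eta$ such that
\[
\|\eta\|<\delta,\qquad M(\eta)=0,\qquad\dist(g_\eta,g_0)\le\tau\ \text{ on }\overline B .
\]

Let $\mathcal U\subset\B$ be the open set of curves at distance less than $\tau'$ from $f$ on $2\overline B$. Let $\{a_j\}$ be a maximal $\Lambda$-separated subset of $\{a\mid T^af\in\mathcal U\}$. Take $\Lambda\ge 10$ so large that
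\[
C_B\delta\sum_{i\ne j}(1+|z-a_i|)^{-3}\le\min(\tau,\tau')\quad\text{for }|z-a_j|\le2 .
\]
Starting with $f$, perform a modification of the above kind at $a_1$, then at $a_2$, and so on. By \eqref{eq:decay} each step is possible, and the curves converge locally uniformly to a curve $F$ in $X_\s$. This curve satisfies $\dist(F,f)\le C\delta$ on $\C$, with $C$ independent of $\delta$. Each $T^{a_j}F$ is within $2\tau$ of $g_0$ on $\overline B$.

By Lemma~\ref{lm:close}, $F\in\B_\lambda$ if $\delta$ is small. Let $\mu'$ be a weak limit of its orbit averages. The same lemma gives $\rho(\mu')=\rho(\mu)=\rho$.

It remains to check regularity. Put $\mathcal U_t=\bigcup_{|a|\le t}T^a\mathcal U$. Since $\mu(\mathcal U)>0$ and $\mu$ is ergodic, $\mu(\mathcal U_t)\to1$ as $t\to\infty$. Let $\mathcal C_t$ be the set of curves in $\B_\lambda$, with values in $X_\s$, for which some translate by $|a|\le t+\Lambda$ is within $2\tau$ of $g_0$ on $\overline B$. This set is compact and consists of regular curves. If $T^af\in\mathcal U_t$, then $a$ is within $t+\Lambda$ of some $a_j$, and so $T^aF\in\mathcal C_t$. As $\mathcal U_t$ is open and $\mathcal C_t$ is closed, $\mu'(\mathcal C_t)\ge\mu(\mathcal U_t)\to1$.
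\end{proof}

\subsection{Counting parameters}

\begin{proposition}\label{prop:lower}
Let $1<\lambda<\lambda'\le2$. Let $\mu$ be an invariant probability measure on $\B_\lambda$, carried by regular curves in $X_\s$. Then $\mdim\B_{\lambda'}\ge2\rho(\mu)$.
\end{proposition}

\begin{proof}
We may assume $\rho(\mu)>0$. For $f$ in $X_\s$, let $E_f=\s/I_f$, a bundle of rank $m$ independent of $f$. The bundle $f^*TX$ is the orthogonal sum of $E_f$ and a flat trivial bundle. Hence $f^*\kappa$ is the first Chern form of $E_f$.

\smallskip
\emph{Step 1: the parameters.} For an $m$-dimensional subspace $\fu\subset\s$, let $Z_\fu(f)$ be the zero divisor of the determinant of $\fu\to E_f$. It is the pull-back of a Schubert divisor. By Crofton's formula, its average over $\fu$, for the unitarily invariant probability measure, is $f^*\kappa$.

By Fubini's theorem we can fix $\fu$ with two properties. The determinant is not identically zero for almost every $f$. The mean number $\nu$ of points of $Z_\fu(f)$ per unit area is finite and at least $\rho(\mu)$.

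Fix $R$ large and $0<\theta<1$. Choose a smooth convex domain $B\ni0$, with closure in $(-R/2,R/2)^2$ and area at least $(1-\theta)R^2$. Let $N(f)$ be the number of points of $Z_\fu(f)$ in $B$, counted with multiplicity. By invariance, $\int N\,d\mu=\nu|B|$, and $Z_\fu(f)$ almost surely misses $\partial B$. We can therefore choose a compact set $K\subset\B_\lambda$ of regular curves in $X_\s$, with $Z_\fu(f)\cap\partial B=\emptyset$ for $f\in K$, such that
\begin{equation}\label{eq:K}
\int_KN\,d\mu\ge(1-\theta)^2\rho(\mu)R^2 .
\end{equation}
From now on, constants may depend on $B$ and $K$.

For $f\in K$, sections of $E_f$ can be regarded as meromorphic $\fu$-valued functions. Their principal parts in $B$ form a space of dimension $N(f)$. Thus the rational $\fu$-valued functions that vanish at $\infty$, have poles only in $B$, and define holomorphic sections of $E_f$ on $\overline B$ form a space of dimension $N(f)$. Let $W(f)\subset\Hs_-$ be the subspace of those that are $O(|z|^{-3})$. Then
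\begin{equation}\label{eq:dim}
\dim_\C W(f)\ge N(f)-2m .
\end{equation}
For $f\in K$, the number of poles is bounded and they stay away from $\partial B$. So the $H^1$ and $L^2$ norms on $W(f)$ are uniformly equivalent.

There are uniformly bounded linear maps $\eta^f\colon W(f)\to\Hs_f$ with $\eta^f(\zeta)_-=\zeta$. To see this, choose a holomorphic complement of $I_f$ near $\overline B$, and let $\eta^f(\zeta)$ be the projection of $\zeta$ to $I_f$ along it. The other component of $\zeta$ is holomorphic on $\overline B$, since it represents the same section of $E_f$ as $\zeta$. One complement serves for all nearby $f$, so the bound is uniform on $K$. By regularity and compactness, there are also uniformly bounded right inverses $S^f\colon\s\oplus\s\to\Hs_f$ of $M_0$.

\smallskip
\emph{Step 2: one modification.} Let $f\in K$ and $\zeta\in W(f)$ with $\|\zeta\|\le r$. Let $g$ be a curve in $X_\s$ with $\dist(g,f)\le C_1r$ on $\C$. Here $C_1$ will be fixed below, and $r$ is small in terms of $C_1$. Cauchy's estimates give $\|P_g-P_f\|=O(r)$. For $w\in\s\oplus\s$ with $|w|\le r$, put
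\[
\eta=P_g\big(\eta^f(\zeta)+S^fw\big)\in\Hs_g .
\]
Since $M_0(\eta^f(\zeta))=M_0(\zeta)=0$, we have
\[
M(\eta)=w+O(r^2),\qquad\partial_wM(\eta)=\mathrm{id}+O(r).
\]
By the contraction principle, $M(\eta)=0$ has a unique solution $w$. It is $O(r^2)$ and depends continuously on $(g,\zeta)$.

For this solution, $\eta=\eta^f(\zeta)+O(r^2)$. In particular $\|\eta\|\le C_0r$ for small $r$, with $C_0$ independent of $C_1$. The exterior factor satisfies $\beta=\zeta+O(r^2)$ in $\Hs$. Both $\beta$ and $\zeta$ vanish to third order at $\infty$, so
\begin{equation}\label{eq:tail}
|\beta(z)-\zeta(z)|\le Cr^2(1+|z|)^{-3},\qquad z\notin B .
\end{equation}

\smallskip
\emph{Step 3: superposition.} Divide $Q_{JR}$ into $J^2$ squares of side $R$. For a curve $f$, let $A$ be the set of centers $a$ of these squares with $T^af\in K$. Put $W=\bigoplus_{a\in A}W(T^af)$, with the maximum norm. By invariance, \eqref{eq:K}, and \eqref{eq:dim}, we can choose $f\in\B_\lambda$, with values in $X_\s$, such that
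\begin{equation}\label{eq:dimW}
\dim_\C W\ge J^2\big((1-\theta)^2\rho(\mu)R^2-2m\big).
\end{equation}

Let $\zeta=(\zeta_a)\in W$ with $\|\zeta\|\le r$. Go through $A$ in a fixed order. At $a$, modify the current curve as in Step~2, with reference curve $T^af$ and parameter $\zeta_a$. The sum of $(1+|z-a|)^{-3}$ over the whole lattice of centers is bounded. By \eqref{eq:decay}, all the intermediate curves are therefore within $C_1r$ of $f$, for a constant $C_1$ depending only on $C_BC_0$ and $R$. This fixes $C_1$.

We obtain a curve $F_\zeta$ that depends continuously on $\zeta$. By Lemma~\ref{lm:close}, $F_\zeta\in\B_{\lambda'}$ when $r$ is small. None of the constants depends on $J$.

The domains $a+B$ have disjoint closures. On the boundary of any one of them, $F_\zeta$ is obtained from $f$ by applying the product of all the exterior factors. By \eqref{eq:tail} and the Campbell--Hausdorff formula, on these boundaries
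\[
F_\zeta(z)=\exp\Big(\sum_{b\in A}\zeta_b(z-b)+O(r^2)\Big)f(z).
\]
There the map $\fu\to T_{f(z)}X$ is uniformly injective, by the choice of $K$. Hence, for two parameters $\zeta,\zeta'$ and $z\in a+\partial B$,
\[
\Big|\sum_{b\in A}(\zeta_b-\zeta'_b)(z-b)\Big|\le C\,d_{JR}(F_\zeta,F_{\zeta'})+Cr^2 .
\]
The terms with $b\ne a$ are holomorphic on $a+\overline B$. The Cauchy projection on $a+\partial B$ removes them and leaves $\zeta_a-\zeta'_a$. Its boundedness in $L^2$ gives
\[
\|\zeta-\zeta'\|\le C_2\,d_{JR}(F_\zeta,F_{\zeta'})+C_2r^2 .
\]

Fix $r$ so small that also $C_2r\le1/4$, and put $\eps=r/(4C_2)$. Take a continuous map from $(\B_{\lambda'},d_{JR})$ to a polyhedron, with fibers of diameter less than $\eps$. Its composition with $\zeta\mapsto F_\zeta$ has fibers of diameter at most $r/2$ on the ball of radius $r$ in $W$. By Gromov's lemma,
\[
\Widim_\eps(\B_{\lambda'},d_{JR})\ge2\dim_\C W .
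\]
Since $\eps$ is independent of $J$, \eqref{eq:dimW} yields
\[
\mdim\B_{\lambda'}\ge2(1-\theta)^2\rho(\mu)-4m/R^2 .
\]
Let $R\to\infty$ and $\theta\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Propositions~\ref{prop:measure} and~\ref{prop:lower} show that $\mdim\B_{\lambda'}\ge2\rho$ for every $\lambda'\in(1,2]$. By \eqref{eq:scale}, $\mdim\B\ge2\rho$. Combining this with \eqref{eq:LW} and Proposition~\ref{prop:upper}, we obtain
\[
2\rho\le\mdim\B\le\liminf_{\eps\to0}\frac{S(\eps)}{|\log\eps|}\le\limsup_{\eps\to0}\frac{S(\eps)}{|\log\eps|}\le2\rho .
\]
Both assertions of the theorem follow. \qed

\begin{thebibliography}{HSU}

\bibitem[Br]{Br} R. Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. \textbf{235} (1978), 213--219.

\bibitem[dC]{dC} B. F. P. da Costa, \emph{Deux exemples sur la dimension moyenne d'un espace de courbes de Brody}, Ann. Inst. Fourier \textbf{63} (2013), 2223--2237.

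\bibitem[De]{De} J.-P. Demailly, \emph{Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie}, Ann. Inst. Fourier \textbf{35} (1985), 189--229.

\bibitem[Er]{Er} A. Eremenko, \emph{Normal holomorphic curves from parabolic regions to projective spaces}, preprint, Purdue University, 1998.

\bibitem[Gr]{Gr} M. Gromov, \emph{Topological invariants of dynamical systems and spaces of holomorphic maps: I}, Math. Phys. Anal. Geom. \textbf{2} (1999), 323--415.

\bibitem[HSU]{HSU} H. Hess, R. Schrader, and D. A. Uhlenbrock, \emph{Kato's inequality and the spectral distribution of Laplacians on compact Riemannian manifolds}, J. Differential Geom. \textbf{15} (1980), 27--37.

\bibitem[LW]{LW} E. Lindenstrauss and B. Weiss, \emph{Mean topological dimension}, Israel J. Math. \textbf{115} (2000), 1--24.

\bibitem[MT]{MT} S. Matsuo and M. Tsukamoto, \emph{Brody curves and mean dimension}, J. Amer. Math. Soc. \textbf{28} (2015), 159--182.

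\bibitem[PS]{PS} A. Pressley and G. Segal, \emph{Loop groups}, Oxford University Press, 1986.

\bibitem[Ra]{Ra} J.-P. Ramis, \emph{Sous-ensembles analytiques d'une vari\'et\'e banachique complexe}, Springer, 1970.

\bibitem[Ts]{Ts} M. Tsukamoto, \emph{Mean dimension of the dynamical system of Brody curves}, Invent. Math. \textbf{211} (2018), 935--968.

\end{thebibliography}

\end{document}
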